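\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Res}{Res}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Observation}[Theorem]{Observation}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Zero-cycles on Enriques and K3 surfaces]{Zero-cycles of degree one on Enriques and K3 surfaces without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}


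\begin{abstract}
Over every number field we construct Enriques surfaces and K3 surfaces
which violate the Hasse principle although they carry a zero-cycle of degree one.
They can be made to acquire a point over any given non-trivial extension of odd degree
at most $9$ resp.~$13$, and the Enriques surfaces are Zariski dense in moduli.
For one K3 surface over $\Q$ we give an explicit equation.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A variety with a rational point carries a zero-cycle of degree one.
The converse holds for torsors under abelian varieties, for quadrics by Springer's theorem,
and for intersections of two quadrics by work of Amer and Brumer.
It fails in general, already for conic bundles over the line,
as shown by Colliot-Th\'el\`ene and Coray \cite{CTC}.

Over a number field, the question is of most interest for varieties with points in every completion,
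because the two local-global problems are expected to behave differently.
Colliot-Th\'el\`ene conjectures that the Brauer--Manin obstruction is the only one
for zero-cycles of degree one \cite{CT}.
For rational points this is false, by Skorobogatov's bielliptic surface \cite{Sk99}.

Consider the four classes of minimal surfaces of Kodaira dimension zero.
For torsors under abelian surfaces there is no difference between the two existence problems.
For bielliptic surfaces there is: Creutz found a zero-cycle of degree one on Skorobogatov's surface \cite{Creutz}.

This paper treats the other two classes, Enriques surfaces and K3 surfaces.
Failures of the Hasse principle are known for both, see for instance \cite{VAV} and \cite{BV}.
The Enriques surface of V\'arilly-Alvarado and Viray has no Brauer--Manin obstruction by \cite{BBMPV},
so the conjecture predicts that it has a zero-cycle of degree one.
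There are also results on zero-cycles which are conditional on conjectures for rational points on K3 surfaces \cite{Ier}, \cite{BB}.
However, we are not aware of an Enriques surface, or of a K3 surface,
which has been proved both to violate the Hasse principle and to carry a zero-cycle of degree one.
We show unconditionally that such surfaces exist over every number field.

\begin{Theorem}
\label{thm}
Let $L/k$ be an extension of number fields of odd degree $n$ with $3\leq n\leq 9$.
Then there are Enriques surfaces $Y$ over $k$ such that
\begin{enumerate}[(i)]
\item
$Y(k_v)\neq\emptyset$ for every place $v$ of $k$;
\item
$Y(k)=\emptyset$;
\item
$Y$ has a point over $L$ and a point over a quadratic extension of $k$,
hence a zero-cycle of degree one.
\end{enumerate}
These surfaces are Zariski dense in the moduli space of Enriques surfaces.
\end{Theorem}

\begin{Theorem}
\label{thm:K3}
Let $L/k$ be an extension of number fields of odd degree $n$ with $3\leq n\leq 13$.
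Then there are K3 surfaces over $k$ with the properties (i)--(iii).
\end{Theorem}

Both proofs exploit that the three non-zero elements of $(\Z/2\Z)^2$ add up to zero.
At one place, the local points of our surfaces have an invariant in this group
which takes exactly the three non-zero values.
The other places force a rational point to have invariant zero,
whereas for a closed point they only restrict the sum over the conjugates.
Rather than searching for such a closed point on a given surface,
we fix the point first and then build the surface and its obstruction around it.

Section \ref{s:int} provides the interpolation result which makes this possible.
Section \ref{s:fam} introduces the Enriques surfaces, and Section \ref{s:loc} analyses their local points.
Theorem \ref{thm} is proved in Section \ref{s:tw} by excluding the twists of the K3 cover.
Section \ref{s:K3} proves Theorem \ref{thm:K3},
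and the last section works out an example over $\Q$ which can be checked by hand.

\subsubsection*{Conventions}
Throughout, $L/k$ is an extension of number fields of odd degree $n\geq 3$, and $L_v=L\otimes_k k_v$.
Finite sets of places called $S, S_0, S_1$ contain the archimedean places.
A finite place is \emph{odd} if it does not divide $2$.
For invertible elements of a ring, $d\sim d'$ means that $d/d'$ is a square.
Zero counts as a square.

\section{Double covers through a given point}
\label{s:int}

Our surfaces will be birational to double covers of rational surfaces,
with branch equation varying in an affine space.
A given $L$-point of the base lifts to the cover if the branch equation takes a square value there.
This leads to the following set-up.

Let $E$ be a finite-dimensional $k$-vector space with a fixed basis,
which we also view as an affine space over the ring of integers of $k$.
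Fix a surjective $k$-linear map and an element
\[
\ev:\; E\to L, \qquad \gamma\in L.
\]
Let $B$ be a closed subscheme of this affine space, possibly empty,
whose generic fiber has codimension at least $2$.

\begin{Definition}
An open set $U_v\subset E\otimes k_v$ is called \emph{adapted}
if it contains some $b$ such that $\gamma+\ev(b)$ is an invertible square in $L_v$.
\end{Definition}

\begin{Proposition}
\label{prop:int}
There is a finite set of places $S_0$ with the following property.
Let $S\supset S_0$ be finite, let $v_*\in S$,
and let an adapted open set $U_v$ be given for each $v\in S\setminus\{v_*\}$.
Then the elements $b\in E$ such that
\begin{enumerate}[(i)]
\item
$\gamma+\ev(b)$ is a non-zero square in $L$,
\item
$b\in U_v$ for all $v\in S\setminus\{v_*\}$,
\item
$b$ is integral, with reduction outside $B$, at all $v\notin S$
\end{enumerate}
are Zariski dense in $E$.
\end{Proposition}

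\begin{proof}
Choose a linear section $s$ of $\ev$ and consider the morphism of affine spaces over $k$
\[
\Phi:\; \A^N = L\times\ker(\ev)\to E, \qquad (w,b')\mapsto s(w^2-\gamma)+b'.
\]
It is finite and surjective, since over $\bar k$ the map $w\mapsto w^2$ squares $n$ coordinates.
Thus $\Phi^{-1}(B_k)$ has codimension at least $2$.
Choose $S_0$ such that, at every $v\notin S_0$, the map $\Phi$ has integral coefficients
and sends some integral point to a point with reduction outside $B$.

The complement of a closed subset of codimension at least $2$ in $\A^N_k$
satisfies strong approximation off any one place \cite[Prop.~3.6]{CX}.
The open sets $\Phi^{-1}(U_v)$ are non-empty because the $U_v$ are adapted.
Strong approximation off $v_*$ therefore gives $k$-points of $\A^N$ whose images satisfy (ii) and (iii).
By shrinking the local condition at one place, we can make these points avoid any given proper closed subset of $\A^N$.
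This yields $w\neq 0$, hence (i), as well as the density.
\end{proof}

\section{A family of Enriques surfaces}
\label{s:fam}

Let $q_1(x), q_2(y)$ be non-degenerate quadratic forms over $k$ in $x=(x_0,x_1)$ resp.~$y=(y_0,y_1)$.
Fix quartic forms $a(x)$ coprime to $q_1$ and $c(y)$ coprime to $q_2$.
Let $E$ be the $9$-dimensional space of forms of bidegree $(2,2)$ in $(x,y)$, with its monomial basis.
For $b\in E$ consider the surface
\[
X_b:\qquad q_1(x)=q_2(y), \qquad w^2=a(x)+b(x,y)+c(y)
\]
in $\PP(1,1,1,1,2)$.
It is a double cover of a smooth quadric, branched along a quartic section.
The linear system spanned by $a+c$ and $E$ has no base points on the quadric.
By Bertini, $X_b$ is thus a smooth K3 surface for $b$ in a dense open subset of $E$.
We tacitly restrict to these $b$ when speaking about the surfaces.

The involution
\[
\imath:\; (x,y,w)\mapsto(x,-y,-w)
\]
acts freely on $X_b$.
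Indeed a fixed point has $y=w=0$ or $x=w=0$, and both cases are excluded by the coprimality assumptions.
Hence
\[
Y_b=X_b/\langle\imath\rangle
\]
is an Enriques surface.
Over $\bar k$ this is Horikawa's representation by $\imath$-invariant curves of bidegree $(4,4)$ on $\PP^1\times\PP^1$.
As $a,b,c$ vary, it gives the general Enriques surface \cite[VIII.18]{BHPV}.

For any field $F\supset k$, the \'etale double cover $X_b\to Y_b$ defines a map
\[
\delta:\; Y_b(F)\to F^\times/F^{\times 2}.
\]
The points with $\delta=d$ are the images of the $F$-points of the quadratic twist
\begin{equation}
\label{eq:twist}
X_b^d:\qquad q_1(x)=d\,q_2(y), \qquad d\,w^2=a(x)+d\,b(x,y)+d^2c(y).
\end{equation}
Where $q_1q_2\neq 0$, we can eliminate $d$ to obtain
\begin{equation}
\label{eq:Y}
w^2=b+g, \qquad g=a\,\frac{q_2}{q_1}+c\,\frac{q_1}{q_2}.
\end{equation}
Note that $g$ is bihomogeneous of bidegree $(2,2)$.

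\begin{Observation}
\label{obs}
Let $Q\in(\PP^1\times\PP^1)(F)$ with $(q_1q_2)(Q)\neq 0$.
If $(b+g)(Q)$ is a square, then $Q$ gives a point in $Y_b(F)$ with $\delta\sim(q_1q_2)(Q)$.
If $q_1$ and $q_2$ are anisotropic over $F$, then every point of $Y_b(F)$ arises in this way.
\end{Observation}

In particular, $Y_b$ always has a point over some quadratic extension of $k$.
The following lemma controls almost all places.
It is essential that its hypotheses do not involve the smoothness of the reduction of $Y_b$.

\begin{Lemma}
\label{lem:good}
Let $v$ be an odd place at which $q_1,q_2,a,b,c$ are integral, and at which
the discriminants of $q_1,q_2$ and the resultants $\Res(q_1,a)$, $\Res(q_2,c)$ are units.
\begin{enumerate}[(i)]
\item
Every class in $\delta(Y_b(k_v))$ has even valuation.
\item
If the size of the residue field exceeds an absolute constant, then $Y_b(k_v)\neq\emptyset$.
\end{enumerate}
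\end{Lemma}

\begin{proof}
\textit{(i)}
Assume that \eqref{eq:twist} has a solution with $v(d)=1$, scaled such that $(x,y)$ is integral and primitive.
If $x$ is primitive, then $v(q_1(x))>0$.
So $a(x)$ is a unit, and the right-hand side of the second equation has valuation $0$.
Otherwise $y$ is primitive and $v(q_2(y))>0$.
So $c(y)$ is a unit, and the right-hand side has valuation $2$.
In neither case can it equal $dw^2$.

\textit{(ii)}
Fix an integral $y$ such that $q_2(y)$ is a unit.
Then
\[
q_1^2\,(b+g)=q_1\cdot\bigl(aq_2+bq_1+cq_1^2/q_2\bigr)
\]
is an integral sextic form in $x$ whose reduction has simple zeros at the zeros of $q_1$.
It therefore defines a geometrically irreducible double cover of $\PP^1$ over the residue field, of genus at most $2$.
If this field is large, the Weil bound shows that the sextic takes a non-zero square value.
Now apply Hensel's lemma and Observation \ref{obs}.
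\end{proof}

\section{Local analysis}
\label{s:loc}

In this section and the next, we assume $n\leq 9$.
Let $\tilde L$ be the Galois closure of $L/k$.

\subsection{The quadratic forms}
\label{ss:q}

Choose two odd places $v_0, v_1$ which split completely in $L$.
At each of them, let $\pi$ denote a uniformizer and $\varepsilon$ a non-square unit.
By weak approximation, choose $q_1,q_2$ over $k$ which are integral at both places and satisfy
\[
q_1\equiv\varepsilon(x_0^2-\pi x_1^2), \qquad q_2\equiv y_0^2-\varepsilon\pi y_1^2 \qquad \pmod{\pi^2}.
\]
Both forms are anisotropic at $v_0$ and $v_1$.
The square class of $q_1q_2$ at a local point $(x,y)$ depends only on its reduction:
\begin{equation}
\label{eq:table}
\begin{array}{|c|cc|}
\hline
& y\not\equiv(0:1) & y\equiv(0:1)\\
\hline
x\not\equiv(0:1) & \varepsilon & -\pi\\
x\equiv(0:1) & -\varepsilon\pi & 1\\
\hline
\end{array}
\end{equation}
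Each of the four square classes occurs exactly once.

Let $D_1,D_2$ be the discriminants of $q_1,q_2$, and put $K=k(\sqrt{D_1},\sqrt{D_2})$.
At $v_0$ and $v_1$ we have $D_1\sim\pi$ and $D_2\sim\varepsilon\pi$.
Hence $K/k$ has local degree $4$ at $v_0$, and it is linearly disjoint from $\tilde L/k$.
Fix an odd place $v_2$ which splits completely in $\tilde LK$.

The quartic forms $a,c$ are fixed arbitrarily, subject to the coprimality assumptions.

\subsection{The point over $L$}
\label{ss:P}

For $i=0,1,2$, an $L$-point has $n$ conjugates over $k_{v_i}$.
By weak approximation over $L$, choose
\[
P\in(\PP^1\times\PP^1)(L)
\]
with $(q_1q_2)(P)\neq 0$ and the following properties.
\begin{enumerate}[(P1)]
\item
At $v_0$, one conjugate reduces to $((1:0),(0:1))$, one reduces to $((0:1),(1:0))$,
and the other $n-2$ reduce to $((1:0),(1:0))$.
\item
At $v_1$, all conjugates reduce to $((1:0),(1:0))$.
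\item
At $v_2$, the value of $q_1q_2$ is a non-square at exactly one conjugate.
\item
The conjugates of $P$ impose independent conditions on $E$.
\end{enumerate}
Here (P3) is possible because $q_1,q_2$ are isotropic at $v_2$.
Condition (P4) is Zariski open, and it is non-empty because $n\leq\dim E$.

Fix homogeneous coordinates for $P$ and put
\[
\ev(b)=b(P), \qquad \gamma=g(P), \qquad \delta_P=(q_1q_2)(P), \qquad d_0=N_{L/k}(\delta_P).
\]
By (P4), $\ev$ is surjective, so we are in the set-up of Section \ref{s:int}, with $B=\emptyset$.
Since $n$ is odd, (P1), (P2) and \eqref{eq:table} give
\begin{equation}
\label{eq:d0}
d_0\sim 1 \ \text{ in } k_{v_0}, \qquad \delta_P\sim d_0 \ \text{ in } L_{v_1}.
\end{equation}

\subsection{Prescribing the local invariants}

\begin{Proposition}
\label{prop:loc}
In each of the following cases there is an adapted open set $U_v\subset E\otimes k_v$
such that the stated property holds for all $b\in U_v$.
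\begin{enumerate}[(i)]
\item
For any place $v$: $\;Y_b(k_v)\neq\emptyset$.
\item
For a finite place $v$ such that $q_1,q_2$ are anisotropic over $k_v$,
the product $q_1q_2$ represents the square class of $d_0$ over $k_v$, and $\delta_P\sim d_0$ in $L_v$:
\[
\delta(Y_b(k_v))=\{d_0\}.
\]
\item
For $v=v_0$: $\;\delta(Y_b(k_v))$ consists of the three non-trivial square classes.
\end{enumerate}
\end{Proposition}

\begin{proof}
In each case we choose some $b_0\in E\otimes k_v$, then $\lambda\in k_v$ of large absolute value,
and then a small neighbourhood $U_v$ of $\lambda^2b_0$.
Thus $\lambda^{-2}(b+g)$ is as close to $b_0$ as we like, uniformly on compact sets avoiding the zeros of $q_1q_2$.
Since square classes are open, we can ensure that $b+g\sim b_0$
\begin{itemize}
\item
at $P$, provided that $b_0(P)$ is invertible in $L_v$, and
\item
on any given compact subset of $(\PP^1\times\PP^1)(k_v)$ where $b_0q_1q_2$ has no zeros.
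\end{itemize}
In particular, $U_v$ is adapted as soon as $b_0(P)$ is an invertible square.
The local points are then read off from Observation \ref{obs}.

\textit{(i)}
Take $b_0=h^2$ for a form $h$ of bidegree $(1,1)$ over $k$ with $h(P)\neq 0$.
For the compact set take any one point where $hq_1q_2\neq 0$.

\textit{(ii)}
Take $b_0=d_0q_1q_2$, so that $b_0(P)=d_0\delta_P$ is a square.
For the compact set take all of $(\PP^1\times\PP^1)(k_v)$.
Then $b+g$ is a square exactly where $q_1q_2\sim d_0$.

\textit{(iii)}
Take
\[
b_0=x_0^2y_0^2+x_0^2y_1^2+x_1^2y_0^2+\varepsilon x_1^2y_1^2.
\]
This is a non-zero square at all conjugates of $P$ by (P1), and these realise the three non-trivial classes.
It is a non-square on the compact set where $x\equiv y\equiv(0:1)$.
By \eqref{eq:table}, this excludes the trivial class.
\end{proof}

\section{Twists of the K3 cover}
\label{s:tw}

By \eqref{eq:d0} and Proposition \ref{prop:loc} (iii), the twist by $d_0$ can be deprived of points at $v_0$.
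All other twists will be excluded by Proposition \ref{prop:loc} (ii).
For this we need enough places at which that statement applies.

\begin{Lemma}
\label{lem:cheb}
Let $e\in k^\times$ with $e\not\sim 1$ and $e\not\sim D_1D_2$.
Then there are infinitely many odd places $v$ such that
$q_1,q_2$ are anisotropic over $k_v$, $\delta_P\sim d_0$ in $L_v$, and $e$ is not a square in $k_v$.
\end{Lemma}

\begin{proof}
Let $\delta_1,\hdots,\delta_n$ be the images of $\delta_P$ under the $k$-embeddings $L\to\tilde L$.
Write $\Gamma=\Gal(\tilde L/k)$ and
\[
M=\tilde LK(\sqrt{\delta_1},\hdots,\sqrt{\delta_n}).
\]
A choice of the square roots gives an embedding
\begin{equation}
\label{eq:Gal}
\Gal(M/k)\hookrightarrow(\{\pm1\}^n\rtimes\Gamma)\times\Gal(K/k).
\end{equation}
The image surjects onto $\Gamma\times\Gal(K/k)$ by \ref{ss:q}.
By (P3), a decomposition group at $v_2$ is generated by a single sign change.
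Since $\Gamma$ is transitive, the image contains all sign changes.
Hence \eqref{eq:Gal} is an isomorphism.

Let $\tau\in\Gal(K/k)$ change the signs of both $\sqrt{D_1}$ and $\sqrt{D_2}$, and let $\mathbf{-1}=(-1,\hdots,-1)$.
Put
\[
\mathcal C=\{(\sigma,\tau) : \sigma\in\Gamma \text{ or } \sigma=\mathbf{-1}\}.
\]
Consider an odd place $v$, unramified in $M$, with a Frobenius element $(\sigma,\tau)\in\mathcal C$.
Then $q_1,q_2$ are anisotropic over $k_v$.
If $\sigma\in\Gamma$, then $\sigma$ permutes the chosen square roots, so $\delta_P$ is a square in $L_v$, and so is its norm $d_0$.
If $\sigma=\mathbf{-1}$, then all $\delta_i$ lie in the non-trivial unramified square class of $k_v$,
and so does their product $d_0$ because $n$ is odd.
In both cases $\delta_P\sim d_0$ in $L_v$.

By the Chebotarev density theorem, it remains to find an element of $\Gal(M(\sqrt e)/k)$
which restricts to an element of $\mathcal C$ and moves $\sqrt e$.
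This is clear if $\sqrt e\notin M$.
Otherwise $e$ defines a quadratic character $\chi$ of $\Gal(M/k)$.
Suppose that $\chi$ is trivial on $\mathcal C$.
Then it is trivial on $\tau$, on $\Gamma$ and on $\mathbf{-1}$.
Its restriction to $\{\pm1\}^n$ is $\Gamma$-invariant, hence trivial or equal to the product of the coordinates.
The product takes the value $-1$ on $\mathbf{-1}$, so the restriction is trivial.
Thus $\chi$ factors through $\Gal(K/k)/\langle\tau\rangle$.
This means $e\sim 1$ or $e\sim D_1D_2$, contrary to the assumption.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Let $S_0$ be given by Proposition \ref{prop:int}.
Choose a finite set $S_1$ containing $S_0$ and $v_0,v_1,v_2$ such that, at every $v\notin S_1$,
the element $d_0$ is a unit and both parts of Lemma \ref{lem:good} apply to every integral $b$.
The group
\[
\Sigma=\{e\in k^\times/k^{\times2} : v(e) \text{ is even for all } v\notin S_1\}
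\]
is finite and contains $d_0$.
For each $e\in\Sigma\setminus\{1,D_1D_2\}$, choose a place $v_e\notin S_1$ as in Lemma \ref{lem:cheb}.
Let $S$ consist of $S_1$ and the places $v_e$.

Proposition \ref{prop:loc} (ii) applies at $v_1$, by \eqref{eq:table} and \eqref{eq:d0}.
It also applies at each $v_e$, because a binary form with unit discriminant at an odd place represents all units.
We choose $U_v$ according to
\begin{itemize}
\item
Proposition \ref{prop:loc} (iii) at $v_0$,
\item
Proposition \ref{prop:loc} (ii) at $v_1$ and at the places $v_e$,
\item
Proposition \ref{prop:loc} (i) at all other places of $S\setminus\{v_2\}$.
\end{itemize}
Proposition \ref{prop:int} with $v_*=v_2$ produces a Zariski dense set of $b\in E$.
Take any of them with $X_b$ smooth, and let $Y=Y_b$.

By construction, $(b+g)(P)$ is a square, so $Y(L)\neq\emptyset$.
Together with the quadratic points from \eqref{eq:Y}, this gives (iii).

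There are local points at $v_2$, because this place splits in $L$.
There are local points at the other places of $S$ by the choice of the $U_v$,
and outside $S$ by Lemma \ref{lem:good} (ii).
This gives (i).

Assume that $Y$ has a $k$-point, and let $d$ be its image under $\delta$.
By Lemma \ref{lem:good} (i), $d$ has even valuation outside $S$.
Moreover $d\sim d_0$ at $v_1$ and at all places $v_e$.
Hence $d/d_0$ lies in $\Sigma$, and it is a square at all these places.
The choice of the $v_e$ leaves only $d/d_0\sim 1$ and $d/d_0\sim D_1D_2$.
The latter is impossible, because $D_1D_2\sim\varepsilon$ at $v_1$.
So $d\sim d_0$, and by \eqref{eq:d0} the class $d$ is trivial at $v_0$.
This contradicts the choice of $U_{v_0}$ and proves (ii).

Finally, the pair $(a,c)$ was an arbitrary $k$-point of a dense open set,
and for each such pair we found a Zariski dense set of $b$.
The resulting triples $(a,b,c)$ are therefore Zariski dense in a parameter space
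which dominates the moduli space. \qed

\section{K3 surfaces}
\label{s:K3}

A K3 surface has no non-trivial geometric \'etale covers.
We therefore replace $\delta$ by two Brauer classes which are pulled back from a Ch\^atelet surface.
In this section, $n\leq 13$.

\subsection{The Ch\^atelet surface}
\label{ss:Z}

Choose an odd place $v_0$ with large residue field which splits completely in $L$.
Let $\alpha\in k$ be a uniformizer at $v_0$, and let $e_1,\hdots,e_4\in k$ be integral at $v_0$ with distinct reductions.
Consider the standard smooth projective conic bundle
\[
Z:\qquad y^2-\alpha z^2=(t-e_1)(t-e_2)(t-e_3)(t-e_4)\,x^2
\]
over the $t$-line.
Polynomials in $t$ are understood as binary forms of the appropriate degree.
The anticanonical system of $Z$ is spanned by $x,xt,xt^2,y,z$ and has no base points.
The space
\[
E=H^0(Z,-2K_Z)
\]
has dimension $13$, and it contains $f(t)x^2$ for every quartic $f$.
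For $G$ in a dense open subset of $E$, the double cover
\[
X_G:\qquad w^2=G
\]
of $Z$ is a smooth K3 surface.
The value of $G$ at a point of $Z$ is well-defined up to non-zero squares.

We use two facts, valid over every number field $F\supset k$.
The group $\Br(Z_F)/\Br(F)$ is generated by the quaternion classes
\[
A_i=\bigl(\alpha,\,(t-e_i)(t-e_4)\bigr), \qquad i=1,2,
\]
see \cite[\S7.1]{Sk}.
Moreover $Z(F)$ is dense in the set of adelic points orthogonal to $\Br(Z_F)$,
by the theorem of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite[Thm.~8.11]{CTSSD}.

The singular points of the fibers $t=e_i$ are $k$-rational.
By the two facts, $Z(k)$ is thus Zariski dense.
Fix $Q\in Z(k)$ with $t_Q=t(Q)\notin\{e_1,\hdots,e_4,\infty\}$, and define
\[
\rho_v:\; Z(k_v)\to(\tfrac12\Z/\Z)^2, \qquad R\mapsto\bigl(\inv_v A_i(R)-\inv_v A_i(Q)\bigr)_{i=1,2}.
\]
These maps are locally constant, and they vanish on the fiber $t=t_Q$.
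They vanish identically if $\alpha$ is a square in $k_v$, and for all $v$ outside a finite set $S_1\ni v_0$.
By reciprocity,
\begin{equation}
\label{eq:rec}
\sum_v\rho_v(R)=0 \qquad\text{for all } R\in Z(k).
\end{equation}

\subsection{Local analysis}
\label{ss:locK3}

Let $t\in k_{v_0}$ be integral and not congruent to any $e_i$.
The fiber over $t$ has a $k_{v_0}$-point if and only if $\prod(t-e_i)$ is a square in the residue field.
The value of $\rho_{v_0}$ on this fiber is determined by the quadratic characters of $(t-e_i)(t-e_4)$ for $i=1,2$.
As the residue field is large, the Weil bound shows that the quadratic characters of the four numbers $t-e_i$ can be prescribed at will.
Hence there are points $Q_1,Q_2,Q_3\in Z(k_{v_0})$, lying over such values $t_1,t_2,t_3$,
at which $\rho_{v_0}$ takes the three non-zero values.

No point of the compact set $\{\rho_{v_0}=0\}$ lies over the residue disc of one of the $t_j$.
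Also $x$ has no zeros on $Z(k_{v_0})$, since $\alpha$ is not a square.
So $\alpha(t-t_1)^2(t-t_2)(t-t_3)x^2$ has odd valuation on this compact set.
For small $\eta\neq 0$, the section
\[
G_{v_0}=\bigl(\alpha(t-t_1)^2(t-t_2)(t-t_3)+\eta^2\bigr)x^2
\]
is therefore a non-square on $\{\rho_{v_0}=0\}$ and a non-zero square at $Q_1,Q_2,Q_3$.

Next let $v\in S_1\setminus\{v_0\}$.
If $\alpha$ is a square in $k_v$, put $G_v=x^2$.
Otherwise put
\[
G_v=\bigl(\alpha(t-t_Q)^4+\eta^2\bigr)x^2
\]
for small $\eta\neq 0$.
In both cases, $G_v$ is a non-square on the compact set $\{\rho_v\neq 0\}$ and a non-zero square at $Q$.

For each $v\in S_1$, these properties persist on a neighbourhood $U_v$ of $G_v$.

\subsection{Proof of Theorem \ref{thm:K3}}

Define an adelic point of $Z_L$ as follows.
At the $n$ places above $v_0$, take $Q_1$, $Q_2$ and $n-2$ times $Q_3$.
At all other places take $Q$.
The three non-zero elements of $(\frac12\Z/\Z)^2$ add up to zero, and $n-2$ is odd.
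Hence this adelic point is orthogonal to $\Br(Z_L)$.
This remains true after moving the $n$ points above $v_0$ slightly,
so we may assume that they impose independent conditions on $E$.

Let $P\in Z(L)$ approximate this adelic point closely at all places above $S_1$.
Trivialise $-K_Z$ at $P$, and put $\ev(G)=G(P)$ and $\gamma=0$.
Then $\ev$ is surjective, and $U_v$ is adapted for each $v\in S_1$.

Let $B$ be the Zariski closure, over the ring of integers, of the set of squares of anticanonical sections.
Its generic fiber has codimension $13-5=8$.
Consider a place $v$ outside a sufficiently large finite set.
If $G$ is integral at $v$ with reduction outside $B$, then the reduction of $X_G$ is geometrically integral.
By the Lang--Weil estimates, which are uniform in $G$, it has a smooth point over the residue field.
So $X_G(k_v)\neq\emptyset$.

Let $S$ contain this finite set, $S_1$, the set $S_0$ from Proposition \ref{prop:int},
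and a place $v_*\notin S_1$ which splits completely in $L$.
Choose an anticanonical section $h$ over $k$ which vanishes neither at $P$ nor at $Q$.
For $v\in S\setminus(S_1\cup\{v_*\})$, let $U_v$ be a neighbourhood of $h^2$ on which the value at $Q$ remains a square.
This set is adapted.

Proposition \ref{prop:int} now gives $G\in E$ such that $X=X_G$ is a smooth K3 surface with $X(L)\neq\emptyset$.
It has a point of degree at most $2$ above $Q$, and by construction it has points over every completion.
The image $R\in Z(k)$ of a $k$-point of $X$ would satisfy
\[
\rho_{v_0}(R)\neq 0, \qquad \rho_v(R)=0 \ \text{ for all } v\neq v_0,
\]
by \ref{ss:locK3}.
This contradicts \eqref{eq:rec}, so $X(k)=\emptyset$. \qed

\begin{Remark}
In both theorems the absence of rational points is explained by the Brauer--Manin obstruction.
For Theorem \ref{thm}, this follows from the comparison with abelian descent in \cite[\S6.1]{Sk}.
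Our method does not decide whether the surface of \cite{VAV}, \cite{BBMPV}, which has no such obstruction,
carries a zero-cycle of degree one.
The bounds $9$ and $13$ are the dimensions of the spaces $E$, and we do not claim that they are optimal.
\end{Remark}

\section{An explicit equation}
\label{s:explicit}

We conclude with a K3 surface over $\Q$ for which the real place takes the role of $v_0$.

\begin{Proposition}
\label{prop:ex}
The minimal smooth projective model of
\begin{equation}
\label{eq:ex}
z^2+(w^2+5t^2-5t)^2=729\,t^2(t-1)^2-100\,(t^2-t+1)^3
\end{equation}
is a K3 surface.
It has points over all completions of $\Q$, over $\Q(\sqrt{-1})$ and over the cubic field $\Q(\cos(2\pi/7))$,
but it has no rational point.
\end{Proposition}

Write $\ell=t(t-1)$.
The right-hand side of \eqref{eq:ex} is $p=729\ell^2-100(\ell+1)^3$.
As a sextic form in $(s,t)$, it factors as $p=p_1p_2p_3$ with
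\[
p_i=9m_i^2-4H, \qquad (m_1,m_2,m_3)=(s,\,-t,\,t-s), \qquad H=s^2-st+t^2.
\]
Note that $H=m_i^2+m_im_j+m_j^2$ for any $i\neq j$.

\subsection{Singularities}

Equation \eqref{eq:ex} homogenises to the surface
\[
z^2=s^2p(s,t)-\bigl(w^2+5s^2t(t-s)\bigr)^2
\]
of degree $8$ in $\PP(1,1,2,4)$.
A singular point with $s\neq 0$ would give a multiple root of $p$ or of $p-25\ell^2$.
But $\kappa\ell^2-(\ell+1)^3$ has a multiple root in $t$ only for $\kappa=0$ and $\kappa=27/4$,
whereas here $\kappa=729/100$ or $\kappa=704/100$.
So the affine surface \eqref{eq:ex} is smooth.
Along $s=0$ there are two $A_1$ singularities at $t=0$ and an $A_3$ singularity at $w=0$.
Hence the minimal resolution is a K3 surface.

\subsection{Points over extensions}

The point $(t,w,z)=(0,0,10\sqrt{-1})$ is quadratic.
Let $\theta$ be a root of $t^3-t^2-2t+1$, so that $\Q(\theta)=\Q(\cos(2\pi/7))$.
With $u=t^3-3t+1$, one has the identity
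\[
(\ell+1)^3=u^2-3u\ell+9\ell^2.
\]
At $t=\theta$ we have $u=\ell$, so $(\ell+1)^3=7\ell^2$ and $p=29\ell^2$.
Thus
\[
(t,w,z)=\bigl(\theta,\,0,\,2\theta(\theta-1)\bigr)
\]
is a cubic point.

The cubic point is real, and the quadratic point is defined over $\Q_5$.
The fiber $t=0$ is the genus one curve $z^2=-w^4-100$.
It has good reduction, and hence local points, at all primes other than $2$ and $5$.
Over $\Q_2$ take $t=3$ and $w=0$.
Then $z^2=4\cdot(-2239)$, which is soluble since $-2239\equiv 1\pmod 8$.

\subsection{Rational points}

By the Lang--Nishimura lemma, a rational point on the K3 surface gives one
on the projective conic bundle $y^2+z^2=p(s,t)x^2$.
The forms $p_i$ are irreducible, since they have discriminant $96$.
So we obtain coprime integers $s,t$ such that $p_1p_2p_3$ is a non-zero norm from $\Q(\sqrt{-1})$.
We claim that each $p_i$ is then a local norm at every prime $q$.

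For $q\equiv 1\pmod 4$ there is nothing to prove.

Let $q\equiv 3\pmod 4$ with $q\neq 3$.
If $q$ divides $p_i$ and $p_j$ for some $i\neq j$, then $m_i\equiv\pm m_j$.
Hence $p_i\equiv-3m_i^2$ or $p_i\equiv 5m_i^2$, so $q$ divides $m_i$ and $m_j$, which is impossible.
Thus at most one $p_i$ is divisible by $q$, and its valuation is even.

Let $q=3$.
If $3$ divides $H$, then it does so exactly once, and $p_1p_2p_3$ has valuation $3$.
This is impossible for a norm, so all $p_i$ are units.

Let $q=2$.
Two of the $m_i$ are odd, and the corresponding $p_i$ are congruent to $1$ modulo $4$.
So they are local norms, and then so is the third.

This proves the claim.
By Hilbert reciprocity, all three $p_i$ are positive.
On the other hand, $m_1+m_2+m_3=0$ implies that the smallest of the $m_i^2$ is at most $H/3$.
The corresponding $p_i$ is at most $-H<0$.
This contradiction completes the proof of Proposition \ref{prop:ex}. \qed

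\end{document}
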